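\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.7cm]{geometry}
\def\R{\mathbb R}\def\I{\mathbb I}\def\Z{\mathbb Z}\def\D{\mathbb D}
\def\arr{\overleftarrow}
\def\cW{\mathcal W}\def\cN{\mathcal N}\def\cE{\mathcal E}\def\cF{\mathcal F}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{remark}
\newtheorem{exam}[prop]{Example}

\begin{document}
\title{Typicality of infinitely many sinks and of maximal emergence in all differentiable topologies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every compact manifold of dimension $n\ge3$ we construct a $C^1$-open set of diffeomorphisms in which a generic finite-parameter family has, at every parameter, infinitely many sinks and emergence of maximal order $n$. This holds for $C^d$-families of $C^r$-maps whenever $0\le d\le r\le\infty$ and $r\ge1$, and in particular for $C^\infty$-families. For local diffeomorphisms of surfaces we obtain the same conclusion from Berger's conditions, without the parablender hypothesis. Thus the Newhouse phenomenon is locally Kolmogorov typical in the $C^\infty$-topology, and Berger's conjecture on the typicality of super-polynomial emergence holds in dimension at least three.
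\end{abstract}

\section{Introduction}
\subsection{Typical dynamics and the number of attractors}

For a smooth Axiom A diffeomorphism, finitely many attractors describe the statistics of almost every orbit. Newhouse \cite{Ne74} found open sets of diffeomorphisms whose Baire generic elements have infinitely many sinks. Pugh--Shub \cite{PS96} and Palis \cite{Pa00} conjectured that finiteness is restored when genericity is replaced by a probabilistic notion. We use the following one, see \cite{BCP,Be26}.

\begin{defi}
A property is \emph{Kolmogorov typical} in an open set $\cW$ of maps if, for every $k$, a Baire generic $k$-parameter family of maps in $\cW$ satisfies it at Lebesgue almost every parameter.
\end{defi}

The notion depends on the regularity of the families. When they are finitely differentiable in the parameter, finiteness of the attractors is not typical:

\begin{thm}[Berger \cite{Be16,Be17}]
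Let $1\le d\le r\le\infty$ with $d<\infty$. There is an open set of $k$-parameter $C^d$-families of $C^r$-local diffeomorphisms of a surface in which a generic family has infinitely many sinks at every parameter. For $r<\infty$ the same holds for diffeomorphisms in dimension at least three.
\end{thm}

The proof uses a $C^d$-\emph{parablender}, a hyperbolic set whose unstable manifolds cover an open set of $d$-jets in the parameter. This has two costs. The open set shrinks as $d$ grows, so that $C^\infty$-families are out of reach. Moreover the hypothesis bears on the family and not only on its maps, so the theorem does not make the Newhouse phenomenon typical in an open set of maps.

Barrientos and Raibekas \cite{BR21} extended the method to other attractors. Berger, Crovisier and Pujals \cite{BCP} found, for $2\le r<\infty$, open sets of surface maps in which a generic one-parameter $C^r$-family has infinitely many sinks on an open and dense set of parameters. They left open whether this set can be given full measure, and what happens in the $C^\infty$-topology. Recently Mints and Turaev \cite{MT26} proved that in the sectionally dissipative Newhouse domain a \emph{dense} set of $C^\infty$-families has infinitely many sinks on \emph{some} open set of parameters.

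Our \emph{main result}, stated in Section \ref{s:main}, removes both restrictions. It gives $C^1$-open sets of maps in which generic families, of any regularity up to $C^\infty$ and with any number of parameters, have infinitely many sinks at \emph{every} parameter.

\subsection{Emergence}

Let $M$ be a compact manifold of dimension $n$ and let $W_1$ be the Wasserstein distance between probability measures on $M$. Put $\mathsf e_j(z)=\frac1j\sum_{0\le i<j}\delta_{f^i(z)}$. The \emph{emergence} $\cE(f,\epsilon)$, introduced in \cite{Be17}, is the least number $N$ of probability measures $\mu_1,\dots,\mu_N$ such that
\[\limsup_{j\to\infty}\int_M\min_i W_1(\mathsf e_j(z),\mu_i)\,d\mathrm{Leb}(z)\le\epsilon .\]
Its \emph{order} is
\[\overline{\mathrm{Ord}}(f)=\limsup_{\epsilon\to0}\frac{\log\log\cE(f,\epsilon)}{|\log\epsilon|}.\]
One always has $\overline{\mathrm{Ord}}(f)\le n$ \cite{BB21}. Positive order implies super-polynomial emergence.

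Conjecture A of \cite{Be17} asks for an open set of diffeomorphisms in which super-polynomial emergence is typical. Berger and Bochi \cite{BB21} proved that maximal order is locally Baire generic on surfaces. Berger and Biebler \cite{BB23} proved that positive order is dense in the dissipative Newhouse domain. Kolmogorov typicality was obtained among symplectomorphisms by Berger and Turaev \cite{BT25}; see the survey \cite{Be26}. We prove the conjecture in every dimension $n\ge3$, in Kolmogorov's sense and with the optimal order $n$.

We do not treat diffeomorphisms of surfaces, which have no cycle between saddles of different indices, nor analytic families.

\section{Statement of the main Theorem}

Throughout, $M$ is a compact connected Riemannian manifold without boundary, and smooth means $C^\infty$.

\subsection{Spaces of families}

Let $\I^k=[-1,1]^k$, $0\le d\le r\le\infty$ and $r\ge1$. A family $(f_a)_{a\in\I^k}$ of self-maps of $M$ is of class $C^{d,r}_A$ if the derivatives $\partial_a^i\partial_z^jf_a(z)$ exist and are continuous for $i\le d$, $i+j\le r$. It is of class $C^{d,r}_{PS}$ if this holds for $i\le d$, $j\le r$. Each space carries the topology of uniform convergence of these derivatives. It is a Baire space in which smooth families are dense.

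For an open set $\cW\subset C^1(M,M)$ and $X\in\{A,PS\}$, let $\cW^{d,r}_X$ be the open set of \emph{all} $C_X^{d,r}$-families with values in $\cW$.

\subsection{The hyperbolic sets}

Let $f$ be a local diffeomorphism of a surface. Let $K=f(K)$ be a transitive hyperbolic compact set of saddle type and $\arr K$ its space of preorbits. Fix a continuous family of compact local unstable manifolds $W^u_{loc}(\arr x)$, $\arr x\in\arr K$. The set $K$ is a \emph{blender} \cite{BD96} \emph{covering} the open set $O$ if, for every map $C^1$-close to $f$, the continuations of these manifolds cover $O$.

A saddle fixed point $P$ is \emph{area contracting} if the moduli $\lambda<1<\sigma$ of its eigenvalues satisfy $\lambda\sigma<1$.

A fixed source $S$ is \emph{projectively hyperbolic} if its eigenvalues have different moduli. It then has a weak and a strong unstable direction. A \emph{basin} of $S$ is an open neighborhood $B$ with an inverse branch $g:B\to B$ of $f$ whose iterates converge to $S$. The strong direction extends to an invariant foliation $\cF^{uu}$ of $B$. For a smooth family, $\cF^{uu}$ is smooth and depends smoothly on the parameter \cite[Prop.~4.1]{Be17}. An arc has a \emph{robust tangency} with $\cF^{uu}$ if every $C^1$-close arc is tangent to a leaf.

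\subsection{The main Theorem}\label{s:main}

Let $\cW$ be the $C^1$-interior of the set of surface local diffeomorphisms having $K$, $P$, $S$ as above such that:
\begin{enumerate}
\item[$(H_0)$] $K$ is a blender covering a neighborhood $O$ of $S$.
\item[$(H_1)$] $K\subset B$, and its stable direction is transverse to $\cF^{uu}$.
\item[$(H_2)$] A compact arc $\gamma\subset W^s(P)\cap B$ has a robust tangency with $\cF^{uu}$, and $W^u(P)$ meets $W^s(K)$ transversally.
\item[$(H_4)$] No $W^u_{loc}(\arr x)$ is tangent at $S$ to the weak unstable direction.
\end{enumerate}
The numbering is that of \cite{Be17}. We have made the transitivity of $K$ explicit, and we read $(H_4)$ as bearing on every local unstable manifold through $S$. The parablender condition $(H_3)$ is dropped, and nothing is assumed about the dependence on the parameter.

\begin{theo}[Main theorem]\label{A}
Let $0\le k<\infty$, $X\in\{A,PS\}$, $0\le d\le r\le\infty$ and $r\ge1$. For a Baire generic family in $\cW^{d,r}_X$ and every $a\in\I^k$, the map $f_a$ has infinitely many sinks and $\overline{\mathrm{Ord}}(f_a)=2$.
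\end{theo}

\begin{exam}\label{ex}
This simplifies an example of \cite{Be17}. Take disjoint segments $I_1,\dots,I_5\subset(-\frac14,\frac14)$ of length $\frac1{20}$. Let $Q$ send each of them onto $[-1,1]$ by an increasing affine map. Let $u_S\in I_3$ and $u_P\in I_4$ be fixed by $Q$, and let $u_5$ be the center of $I_5$. On the rectangles $R_j=I_j\times[-2,2]$, $j=1,\dots,5$, define $f_0(u,c)$ respectively as
\[(Q(u),\tfrac{2c+1}3),\quad(Q(u),\tfrac{2c-1}3),\quad(Q(u),\tfrac{3c}2),\quad(Q(u),\tfrac c{100}),\quad(u_P+c-(u-u_5)^2,\,u_5-u).\]
Let $K$ be the maximal invariant set of $R_1\cup R_2$. Each point of $O=(-1,1)\times(-\frac34,\frac34)$ has a preimage in $R_1\cup R_2$ with $|c|\le\frac58$. So, robustly, it has a whole preorbit in $O\cap(R_1\cup R_2)$, and $K$ covers $O$.

Take $S=(u_S,0)$, $P=(u_P,0)$, $B=(-1,1)\times(-3,3)$ and $\gamma\subset\{c=(u-u_5)^2\}$. The local unstable manifolds and $\cF^{uu}$ are horizontal. The local stable manifolds and the weak direction are vertical. Hence all the hypotheses hold robustly.

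Lift the five branches to distinct sheets of a self-covering of the torus. They become orientation preserving embeddings with disjoint images, which extend to a diffeomorphism. Projecting back gives an element of $\cW$.
\end{exam}

\begin{theo}\label{B}
If $n=\dim M\ge3$, there is a nonempty open set $\cW\subset\mathrm{Diff}^1(M)$ with the following property. For all $k,X,d,r$ as in Theorem \ref{A}, for a Baire generic family in $\cW^{d,r}_X$ and every $a\in\I^k$, the diffeomorphism $f_a$ has infinitely many sinks and $\overline{\mathrm{Ord}}(f_a)=n$.
\end{theo}

\section{Sketch of proof}
\subsection{A common setting}\label{s:setting}

For $n\ge3$ put $\D=[-1,1]^{n-2}$ and $V=\bigcup_jR_j\times\D$. For a small $\varepsilon>0$, thicken Example \ref{ex} to the embedding
\[F(z,h)=(f_0(z),\ \varepsilon^3h_1+j\varepsilon,\ \varepsilon^2h_2,\dots,\varepsilon^2h_{n-2}),\qquad (z,h)\in R_j\times\D .\]
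We consider diffeomorphisms which, in a chart, are $C^1$-close to $F$ on $V$. A point $z$ whose forward orbit stays in $V$, away from $\bigcup\partial R_j\times\D$, has a strong stable manifold $W^{ss}(z)$ which is a nearly vertical graph over $\D$. Its tangent bundle $E^{ss}$ is dominated by the two other directions. The basin $B$ is now a disc in $W^u(S)$, and $W^s_{loc}(S)=W^{ss}(S)$. Let $E^{cs}$ be the invariant hyperplane field along $W^{ss}(S)$ extending the sum of $E^{ss}$ and the weak direction.

The hypotheses persist in the following form.
\begin{enumerate}
\item[$(H_0)$] For $z$ in a neighborhood $O$ of $S$, $W^{ss}(z)$ meets some $W^u_{loc}(\arr x)$.
\item[$(H_1)$] For $x\in K$, $W^{ss}(x)$ meets $B$ at a point where $W^s(x)$ is transverse to $\cF^{uu}$.
\item[$(H_2)$] is unchanged.
\item[$(H_4)$] At its points in $W^{ss}(S)$, each $W^u_{loc}(\arr x)$ is transverse to $E^{cs}$.
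\end{enumerate}
For $(H_0)$, run the argument of Example \ref{ex} with nearly vertical discs in place of points. The other conditions follow from transversality. For $n=2$ put $V=M$, $W^{ss}(z)=\{z\}$ and $E^{ss}=0$. This gives back the hypotheses of Theorem \ref{A}, so we can treat both cases together.

Fix a smooth map $f_*$ in this setting. Then $\gamma$ crosses $\cF^{uu}$ transversally in opposite directions at two points $z_+,z_-$. Otherwise a first integral of $\cF^{uu}$ would be monotone on $\gamma$, and a small tilt would remove all tangencies. Let $\cN$ be a sufficiently small $C^1$-neighborhood of $f_*$. We keep the same letters for hyperbolic continuations.

Fix an integer $R\ge5$, a compact cube $J\subset\R^k$ and a smooth family $(f_a)$ in $\cN$ defined near $J$. \emph{There is a perturbation} with a given property means that smooth families with this property exist arbitrarily $C^R$-close to $(f_a)$. On $\R^k$ we use the maximum norm. The \emph{color} of a point of a grid $\eta\Z^k$ is its class modulo $5\eta\Z^k$. Cubes of radius $2\eta$ around distinct points of the same color are disjoint. The letters $c,C$ denote positive constants which may change from line to line.

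We use two standard forms of the inclination lemma.

\begin{lemm}\label{incl}
\begin{enumerate}[(a)]
\item \cite[Lemma 1.7]{Be16} For a smooth family of local diffeomorphisms, consider a hyperbolic periodic point and a smooth family of discs transverse to its unstable manifold, of complementary dimension. Their preimages contain discs converging to any given compact disc of its stable manifold, with all derivatives in phase and parameter.
\item Let $f$ be smooth and let $K$ be a transitive hyperbolic set of unstable dimension one whose stable set meets $W^u(P)$ transversally. For all $\arr x\in\arr K$ and large $T$, some arc of $W^u_{loc}(P)$ lying within $e^{-T}$ of $P$ has an iterate, of order at most $CT$, which is $e^{-T}$-close to $W^u_{loc}(\arr x)$ in $C^1$. Its orbit follows the given heteroclinic orbit, then stays near $K$, and finally follows $\arr x$. The constant $C$ is locally uniform in the $C^2$-topology.
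\end{enumerate}
\end{lemm}

The points $g^j(z_+)$ tend to $S$, and the tangent spaces of $W^s(P)$ there tend to $E^{cs}$. By $(H_0)$, $(H_4)$ and Lemma \ref{incl}(b), $P$ has a transverse homoclinic orbit $(y_i)_{i\in\Z}$. We index it so that $y_0\in W^u_{loc}(P)\setminus\{P\}$.

\subsection{The steps}

A \emph{persistent orbit} over an open cube $U$ is an orbit $(z_i(a))_{i\in\Z}$ of $f_a$ in $V$, smooth in $a\in U$, which lies in $W^u_{loc}(P)$ for $i\ll0$.
\begin{itemize}
\item It is a \emph{connection} if, for $i\gg0$, it lies in $W^{ss}(S)$ and $W^u(P)$ is transverse to $E^{cs}$ there.
\item It is a \emph{tangency} if, for $i\gg0$, it lies in $W^s_{loc}(P)$ and $W^u(P)$ is tangent to $W^s(P)$ there.
\item A tangency is \emph{flat} if an arc of $W^u(P)$ around $z_0(a)$, of length independent of $a$, lies in $W^s(P)$.
\end{itemize}
A finite collection of persistent orbits is \emph{separated} if, for each of them and each $a$, the point $z_0(a)$ differs from $P$, from $S$, from the $z_i(a)$ with $i\ne0$, and from all points of the other orbits defined at $a$.

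The heart of the paper is the following statement, proved in Section \ref{s:core}.

\begin{prop}\label{p:conn}
For every $q\ge1$ there are a perturbation, a finite covering of $J$ by arbitrarily small open cubes, and a separated collection consisting of $q$ connections over each cube.
\end{prop}

Here is the idea. Alternating between $S$ and $K$ gives exponentially many orbit segments along which the central derivative stays bounded. Their jets in the parameter have only polynomial size, so many of them have almost the same effect on the central coordinate. A small perturbation gives these twin segments prescribed tiny differences, which serve as binary digits. Choosing an itinerary then amounts to applying a small polynomial control to the central coordinate. The fold of $\gamma$ provides a reflection of this coordinate. With a reflection and small controls, one can steer the jet of $W^u(P)$ onto that of $S$ in polynomial time.

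In Section \ref{s:tang} we deduce:

\begin{prop}\label{p:flat}
There are a perturbation, a finite covering of $J$ by open cubes, and a separated collection consisting of one flat tangency over each cube.
\end{prop}

Two notions measure the size of the homoclinic class of $P$.

\begin{defi}
The saddle $P$ is \emph{$\tau$-thick} if the following holds for every compact $(n-1)$-disc $\Sigma\subset W^s(P)$ and every $C^1$-neighborhood of $\Sigma$. For all small $\delta$, this neighborhood contains at least $\delta^{-\tau}$ pairwise $\delta$-distant discs of $W^s(P)$. Their orbits follow that of $\Sigma$ until it is near $P$, then stay in $V$, and reach $W^s_{loc}(P)$ in $O(|\log\delta|)$ steps. They are hyperbolic with constants independent of $\delta$.

The saddle $P$ is \emph{$\alpha$-rich} if, for a sequence of $\delta\to0$, there are at least $\delta^{-\alpha}$ pairwise $\delta$-distant periodic saddles, homoclinically related to $P$, with periods $O(|\log\delta|)$.
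\end{defi}

We say that $f$ has a property \emph{robustly} if all maps $C^1$-close to $f$ have it. In Section \ref{s:sinks} we prove:

\begin{prop}\label{p:sinks}
Let $N\ge1$.
\begin{enumerate}[(i)]
\item For every $\tau<1$ there is a perturbation such that, for all $a\in J$, there is a sink of period at least $N$ and $P$ is robustly $\tau$-thick.
\item Suppose that $P$ is $\alpha$-rich for every smooth map in a $C^1$-neighborhood of $\{f_a:a\in J\}$, and let $0<\alpha'<\alpha$. There is a perturbation such that every $f_a$, $a\in J$, robustly satisfies $\cE(f_a,\epsilon)\ge\exp(\epsilon^{-\alpha'})$ for some $\epsilon<1/N$.
\end{enumerate}
\end{prop}

Sections \ref{s:A} and \ref{s:B} derive richness from thickness and conclude.

\section{Flat tangency creation (proof of Prop.~\ref{p:flat})}\label{s:tang}

\subsection{Quadratic folds}

\begin{lemm}\label{fold}
There is a perturbation such that, for every $a\in J$, some arc of $W^s(P)\cap B$ has a quadratic tangency with $\cF^{uu}$.
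\end{lemm}

\begin{proof}
Replacing $\gamma$ by $g^j(\gamma)$, assume that it lies in a small $g$-invariant neighborhood $B_0$ of $S$ in $B$, on which $\cF^{uu}$ has a smooth first integral $\ell_a$. We construct arcs one at a time. Let $Z_i$ be the set of $a\in J$ for which none of the first $i$ arcs has a quadratic tangency. We show that $\dim_HZ_i\le k-i/2$, a negative bound meaning that $Z_i$ is empty.

Near $P$, the closures of the forward orbits of $\gamma$ and of the first $i$ arcs lie in $W^s_{loc}(P)$. So they avoid a small ball around some $y_{-j}$, as does $B_0$. Pull back a disc of $W^s(P)$ through $y_{-j}$. Lemma \ref{incl}(a) gives an arc $\gamma'_a\subset W^s(P)\cap B_0$ close to $\gamma$, exactly one iterate of which meets this ball, and this iterate is contained in it. A perturbation in the ball moves $\gamma'_a$ to any prescribed nearby arc, without changing $\ell_a$ or the previous arcs.

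Thus we may replace $h_a(s)=\ell_a(\gamma'_a(s))$ by $h_a(s)-ts$, for any small $t$. The function $h_a'-t$ takes both signs. So the new arc has a quadratic tangency unless $h'_a-t$ has a multiple zero.

Call a parameter cube of side $\rho$ \emph{bad} for $t$ if such a multiple zero occurs at one of its points. Cut the $s$-interval into pieces of length $\sqrt\rho$. If $h''$ vanishes somewhere on the product of the cube and a piece, then $h'$ varies there by $O(\rho)$. Hence the cube is bad for a set of $t$ of measure $O(\sqrt\rho)$.

For $\theta>\dim_HZ_i$, take coverings of $Z_i$ with $\sum\rho^\theta\to0$. The integral in $t$ of $\sum_{\rm bad}\rho^{\theta-1/2}$ tends to $0$. By Fatou's lemma, almost every $t$ gives the required bound for $Z_{i+1}$. In particular $Z_{2k+1}=\varnothing$.
\end{proof}

\subsection{From connections to quadratic tangencies}

Apply Lemma \ref{fold}, then Proposition \ref{p:conn} with $q=R$. Quadratic tangencies with $\cF^{uu}$ persist, and the cubes are small. So over each cube we have a smooth family of hypersurfaces $\Sigma\subset W^s(P)$, transverse to $B$ and quadratically tangent to a leaf of $\cF^{uu}$ at a \emph{fold point}.

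Shrink the cubes slightly; we shall do so again, without mention, to cut off perturbations in $a$. The points $z_0(a)$ lie in $W^s(S)\setminus\{S\}$, whereas the closure of the orbit of a fold point lies in $W^s(P)\cup\{S\}$. So there is a small ball around each $z_0(a)$ which avoids the closures of the fold orbits, of the other connections, and of the rest of its own orbit. We call it the \emph{window} of the connection, and take the windows disjoint. All perturbations in this section and the next are made in windows.

We now follow \cite[\S4]{Be17}. Lift $f_a$ to the bundle of tangent lines of $M$. The strong unstable line at $S$ is a hyperbolic fixed point $\hat S$. Its unstable manifold is the surface formed by the tangent lines of $\cF^{uu}$. Its stable manifold consists of the lines based on $W^s(S)$ and transverse to $E^{cs}$. The lines tangent to $\Sigma$ form a submanifold $\hat\Sigma$ of codimension two. It is transverse to $W^u(\hat S)$ because the fold is quadratic.

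The tangent line of $W^u(P)$ at $z_0(a)$ belongs to $W^s(\hat S)$. By Lemma \ref{incl}(a), a translation which is arbitrarily $C^R$-small in $a$ brings it onto a high preimage of $\hat\Sigma$. Perform this translation in the window. The new orbit follows the connection, then the fold orbit, and is a tangency.

The lift of $W^u(P)$ is not tangent to $W^s(\hat S)$, since $W^u(P)$ is not tangent to $W^s(S)$. So it is not tangent to the preimage of $\hat\Sigma$ either, which means that the tangency is quadratic. We have obtained $R$ quadratic tangencies over each cube. Each visits its own window once and no other window.

\subsection{Passing near $P$}

Take a small chart $(u,y)\in\R\times\R^{n-1}$ at $P$, smooth in $a$ and disjoint from the windows, in which $W^u_{loc}(P)=\{y=0\}$ and $W^s_{loc}(P)=\{u=0\}$. Rescale it to $|u|,|y|\le1$. Given $j,u',y$, there is a unique orbit segment of length $j$ in the chart going from a point $(U_j(u',y),y)$ to a point $(u',Y_j(u',y))$. We omit $a$ from the notation. The following estimates of Shilnikov type are classical.

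\begin{lemm}\label{cross}
Every derivative of $U_j$ in $(a,u',y)$, including that of order zero, is bounded by $e^{o(j)}\sigma^{-j}$, and every derivative of $Y_j$ by $e^{o(j)}\lambda^j$. Moreover $|\partial_{u'}U_j|=e^{o(j)}\sigma^{-j}$.

If $(0,v)\notin E^{ss}$ at $(0,y)$, then $(0,\partial_yY_j\,v)$ has norm $e^{o(j)}\lambda^j$. Its direction approaches the invariant plane field $E^{cu}$ along $W^u_{loc}(P)$ which is transverse to $E^{ss}$.
\end{lemm}

\begin{proof}
By hyperbolicity and the implicit function theorem in the supremum norm, all points $(u_i,y_i)$ of the segment have derivatives bounded independently of $j$. Since the axes are invariant, $u_{i+1}=A_iu_i$ and $y_{i+1}=B_iy_i$, where $A_i,B_i$ are smooth functions of $(a,u_i,y_i)$. Their deviations from the values at $P$ have bounded sum. Leibniz's rule applied to $\prod A_i^{-1}$ and $\prod B_i$ gives the upper bounds.

The bound $\|Df^j\|\le C\sigma^j$ gives the lower bound for $\partial_{u'}U_j$. Finally, $Df^j$ sends $(\partial_yU_j\,v,v)$, which tends to $(0,v)$, to $(0,\partial_yY_j\,v)$. By domination, the iterates of this vector approach $E^{cu}$, on which the strongest contraction rate is $\lambda$.
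\end{proof}

A tangency defines a \emph{transition} $\Theta=(\Theta^u,\Theta^y)$. This is an iterate of $f_a$, passing through the window, from a neighborhood of a point $(u_0,0)$ to a neighborhood of a point of $\{u=0\}$. A perturbation in the window adds to $\Theta^u$ any small function $\kappa(a,u)$ near $(u_0,0)$. The tangency has \emph{contact $p$} if $\Theta^u(u_0+u,0)=c_0u^p+O(u^{p+1})$ with $c_0(a)\neq0$ for all $a$.

\subsection{Raising the order}

The next construction is due to Gonchenko, Turaev and Shilnikov \cite{GTS}; see also \cite{MT26}. We give a proof because we need it over a prescribed cube.

\begin{lemm}
Given a quadratic tangency and a tangency of contact $p\ge2$ over a cube, there is a perturbation in their windows which creates a tangency of contact $p+1$ following the first and then the second.
\end{lemm}

\begin{proof}
Let $\Theta_1,\Theta_2$ be the transitions, based at $u_1,u_2$. Put $\eta(t)=\Theta_1^y(u_1+t,0)$ and
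\[H(t,u)=\Theta_1^u(u_1+t,0)-U_j(u_2+u,\eta(t)),\qquad E(t,u)=\Theta_2^u\big(u_2+u,Y_j(u_2+u,\eta(t))\big).\]
Add a constant $\kappa_1$ to $\Theta_1^u$ and a polynomial $\kappa_2(u)$ of degree less than $p$ to $\Theta_2^u$. The part of $W^u(P)$ which follows $\Theta_2\circ f^j\circ\Theta_1$ is described by $H+\kappa_1=0$. Its final $u$-coordinate is $E+\kappa_2$.

Move the origin of $t$ to the critical point of $H(\cdot,0)$, which is exponentially close. Set $A=\frac12\partial^2_tH(0)$, $\alpha=-\partial_uH(0)$ and $\beta=\partial_tE(0)$. Then $A$ stays away from zero and $|\alpha|=e^{o(j)}\sigma^{-j}$. The vector $(0,\eta'(0))$ is not in $E^{ss}$, and the kernel of $d\Theta_2^u$ at $(u_2,0)$ is $E^{ss}\oplus\R\partial_u$. So Lemma \ref{cross} also gives $|\beta|=e^{o(j)}\lambda^j$.

For either sign, define $\rho,\theta\ne0$ by $A\theta^2=\alpha\rho$ and $\beta\theta=\pm c_0\rho^p$. Thus $\rho^{2p-1}=\alpha\beta^2/(Ac_0^2)$. Both numbers are exponentially small, and the $a$-derivatives of their logarithms are bounded by $e^{o(j)}$. Let $E_0$ be the Taylor polynomial of degree $p-1$ of $E(0,\cdot)$. Lemma \ref{cross} yields
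\[\frac{H(\theta t,\rho u)-H(0)}{\alpha\rho}\to t^2-u,\qquad\frac{E(\theta t,\rho u)-E_0(\rho u)}{c_0\rho^p}\to u^p\pm t\]
on compact sets, with all derivatives in $(a,t,u)$.

On the level curve $t=\sqrt{\nu+u}$ of the first limit, the second is $u^p\pm\sqrt{\nu+u}$. Its $p$-th derivative at $u=0$ is $p!\pm C_p\nu^{1/2-p}$ with $C_p\neq0$. For one sign this has a simple zero $\nu>0$, and the derivative of order $p+1$ does not vanish. For large $j$, the implicit function theorem gives a level $\nu_j(a)$ with the same properties, converging smoothly to $\nu$.

Take $\kappa_1=-H(0)-\alpha\rho\nu_j$, and let $\kappa_2$ cancel the terms of degree less than $p$ of $E$ on this curve. Both are exponentially small, with all their derivatives.
\end{proof}

After $R-1$ applications we have a tangency of contact $R+1$ over each cube. Let $\chi$ be a bump function equal to $1$ near $0$, and add $-\chi((u-u_0)/\delta)\,\Theta^u(u,0)$ to $\Theta^u$. This function has $C^R$-norm $O(\delta)$, and the tangency becomes flat. This proves Proposition \ref{p:flat}.\qed

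\section{Sinks and emergence creation (proof of Prop.~\ref{p:sinks})}\label{s:sinks}

Apply Proposition \ref{p:flat}. The conclusions we want are open, and a perturbation in one window preserves the other flat tangencies. So we may treat one cube at a time. We may assume that $\Theta^u(u,0)=0$ on a segment $I$ independent of $a$.

Since the chart is small, we can choose constants $\bar\lambda<\varrho<1/\bar\sigma$ and an adapted norm such that, in the chart, $f_a$ is $\bar\sigma$-Lipschitz and contracts $|y|$ by $\bar\lambda>\lambda$.

\subsection{Return maps}

\begin{lemm}\label{renorm}
Let $\phi$ be a smooth map from a segment in the interior of $I$ to $(-1,1)$. Let $\psi=\psi_j(a,u)\in\R^{n-1}$ have $C^R$-norm $O(\bar\lambda^j)$. Add to $\Theta^u$ the function
\[\kappa(u)=U_j\big(\phi(u),\Theta^y(u,\psi(u))\big)-\Theta^u(u,\psi(u)).\]
As $j\to\infty$, $\kappa$ tends to $0$ in $C^R$. In the coordinates $(u,\tilde y)$ given by $y=\psi(u)+\varrho^j\tilde y$, $|\tilde y|\le1$, the return map $f^j\circ\Theta$ tends in $C^2$ to $(u,\tilde y)\mapsto(\phi(u),0)$.
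\end{lemm}

\begin{proof}
The first assertion follows from flatness and Lemma \ref{cross}. The image $(u',y')$ of $(u,y)$ satisfies
\[U_j(u',\Theta^y(u,y))-U_j(\phi(u),\Theta^y(u,\psi))=\Theta^u(u,y)-\Theta^u(u,\psi)=O(\varrho^j).\]
By Lemma \ref{cross}, $u'-\phi(u)=O(e^{o(j)}(\sigma\varrho)^j)$ and $\tilde y'=O((\bar\lambda/\varrho)^j)$, with two derivatives.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:sinks}(i)]
Apply the lemma with $\psi=0$ on disjoint subsegments of $I$. On the first one, let $\phi$ be constant, equal to its midpoint. This gives a sink of period at least $j$.

Inside a second one, $I_*$, take $p+1$ disjoint segments of length $|I_*|/2p$; compare \cite{DN05}. Let $\phi$ map $p$ of them affinely onto $I_*$ and have a simple zero on the last. This zero gives a nearly vertical disc of $W^s(P)$. Its preimages of order $\ell$ under the $p$ expanding branches are $p^\ell$ nearly vertical discs. They are pairwise $c(3p)^{-\ell}$-distant, since the branches are $3p$-Lipschitz and have disjoint domains.

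These discs cross $\{y=0\}$ with uniform size and angle. By the inclination lemma, their preimages of some fixed order contain discs as close as required to a given $\Sigma\subset W^s(P)$. So $P$ is $\tau$-thick when $\log p/\log3p>\tau$. Only $C^1$-open conditions were used.
\end{proof}

\subsection{Proof of Proposition \ref{p:sinks}(ii)}

Small sinks have small basins and contribute little to the emergence. We first store a definite volume near a segment of periodic points. Only then do we choose the scale and share this volume among many traps.

\paragraph{Step 1: a reservoir.}
Parametrize $I$ affinely by $[0,12]$, and put $I'=[7.25,7.75]$ and $I''=[10,11]$. Let $X$ be a smooth nondecreasing function, equal to $0$ for $u\le4$ and to $1$ for $u\ge5$. For $0\le\omega\le\frac1{10}$, let $\phi_\omega$ be the time-one map of the vector field $X+\omega$. Take $\chi$ supported in $(\frac12,10)$ and equal to $1$ on $[1,9]$. Consider the equation
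\[\psi_\omega(v)=\chi(v)\,Y_j\Big(v,\Theta^y\big(\phi_\omega^{-1}(v),\psi_\omega(\phi_\omega^{-1}(v))\big)\Big).\]
For large $j$, its right side is a $C^0$-contraction which preserves a $C^{R+1}$-ball of radius $O(\bar\lambda^j)$. As $\phi'_\omega\ge1$, the solution is smooth in $(a,\omega,v)$ by the $C^r$-section theorem \cite{HPS}.

On $[1,7]$ apply Lemma \ref{renorm} to $\phi_\omega$ and $\psi_\omega$. The return map becomes $(\phi_\omega(u),0)+\mathcal R(u,\tilde y)$ with $\mathcal R(u,0)=0$. Fix $j$ so large that $\|\mathcal R\|_{C^2}\le10^{-2}$ and the perturbation is as small as required. On $I'$ add $-\Theta^u(u,\psi_0(u))$, so that the graph of $\psi_0$ over $I'$ is sent into $W^s_{loc}(P)$. The family obtained depends smoothly on $\omega$.

\emph{Claim. There is $m_0>0$ with the following property. Let $I_*\subset I'$ be a segment, and fix a neighborhood of the graph of $\psi_0$ over $I_*$. For all small $\omega>0$, the set of points whose orbit enters this neighborhood has volume greater than $m_0|I_*|$.}

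Start from $u_0\in[2,3]$ and $|\tilde y_0|\le1$. Then $|\tilde y_i|\le100^{-i}$. Up to time $i_0=\lfloor1/2\omega\rfloor$ the orbit stays where $\phi_\omega(u)=u+\omega$. Since $|\partial_u\mathcal R|\le10^{-2}|\tilde y|$, the variational equation gives $\partial u_{i_0}/\partial u_0\in[\frac12,2]$.

Let $\vartheta(u)=\int_0^u(X+\omega)^{-1}$. From time $i_0$ on, each step increases $\vartheta$ by $1+O(100^{-i}/\omega)$. The sum of these errors tends to $0$ with $\omega$. So the orbit enters the neighborhood if $\vartheta(u_{i_0})$ belongs, modulo $1$, to the image under $\vartheta$ of the middle third of $I_*$. The derivative of $u_0\mapsto\vartheta(u_{i_0})$ lies in $[1/2\omega,2/\omega]$. Hence this happens for a set of $u_0$ of length at least $c|I_*|$. Fubini's theorem proves the claim.

We keep $\omega=0$ until the end of Step 4.

\paragraph{Step 2: many periodic measures.}
The counting is of the kind used in \cite{BB21}. Fix a parameter $a_0$. Richness gives $\delta^{-\alpha}$ periodic points $x_i$, with periods at most $\ell=O(|\log\delta|)$, such that the balls $B(x_i,\delta/2)$ are disjoint. Each orbit meets at most $\ell$ balls. So we can keep $L\ge c\delta^{-\alpha}/\ell$ of the points in such a way that no remaining ball contains $P$ or meets the orbit of another remaining point.

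Let $\mu_i$ be their periodic measures. For $A\subset\{1,\dots,L\}$ put
\[\mu_A=\tfrac1L\Big(\sum_{i\in A}\mu_i+(L-|A|)\delta_P\Big).\]
Testing against signed sums of the functions $\max(0,\delta/2-d(\cdot,x_i))$ gives
\[W_1(\mu_A,\mu_{A'})\ge\frac{|A\triangle A'|}{L}\,\frac\delta{2\ell}.\]
A Hamming ball of radius $L/4$ contains an exponentially small proportion of the subsets. So there are $e^{cL}$ subsets whose symmetric differences have at least $L/4$ elements.

Each $\mu_A$ is a limit of periodic measures homoclinically related to $P$: shadow its constituent orbits in turn, for suitable long times. We get
\begin{equation}\label{count}
N_\delta\ge\exp(c\delta^{-\alpha}/|\log\delta|)
\end{equation}
such periodic measures, pairwise $c\delta/|\log\delta|$-distant. Here $c$ may depend on $a_0$ but not on $\delta$.

\paragraph{Step 3: traps.}
A \emph{trap} for a measure $\nu$, with precision $\epsilon'$, is a compact set $\Delta$ such that, for some $T$, $f^T(\Delta)\subset\mathrm{int}\,\Delta$ and $W_1(\mathsf e_T(z),\nu)<\epsilon'$ on $\Delta$. This is an open condition on $f$. Every orbit entering $\Delta$ satisfies $\limsup_jW_1(\mathsf e_j,\nu)\le\epsilon'$.

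Let $\Lambda$ be a Lipschitz constant of the maps in $\cN$. Fix an integer $C_0$ with $\Lambda^2(\bar\sigma\varrho)^{C_0}<1$, and put $\beta=1/(2+C_0)$.

Let $\mathcal O$ be a periodic orbit of $f_{a_0}$ homoclinically related to $P$, with measure $\mu$. Choose transverse heteroclinic orbits from $P$ to $\mathcal O$ and back. These three orbits meet the window in finitely many points. So there is an open interval in $I''$ whose image in the window avoids their closures, for all $a$ near $a_0$. Let $u_*$ be any point of this interval.

Let $q$ be a large multiple of the period. Pull back the hypersurface $\{u=u_*\}$ for $C_0q$ steps near $P$, then for $q$ steps near $\mathcal O$, then for $q$ steps near $P$, using the heteroclinic orbits in between. By Lemma \ref{incl}(a) we get a graph $u=\chi_q(a,y)$ which tends smoothly to $0$. Add $\chi_q(a,\Theta^y(u,0))$ to $\Theta^u$ in a small fixed neighborhood of $(u_*,0)$. A fixed arc of $\{y=0\}$ around $u_*$ now follows this itinerary and lands on $\{u=u_*\}$.

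Let $\Delta$ be the product of this arc with $\{|y|\le\varrho^{C_0q}\}$. Orbits from $\Delta$ stay within $C\Lambda^{2q}(\bar\sigma\varrho)^{C_0q}=o(1)$ of orbits from the arc. They return with $|y|\le\bar\lambda^{C_0q}$. So, for large $q$ and $a$ in a neighborhood of $a_0$ independent of $q$, the set $\Delta$ is a trap for $\beta\mu+(1-\beta)\delta_P$, with a precision fixed beforehand.

Use the orbits of Step 2 and a precision $\epsilon'=c\delta/|\log\delta|$ such that the $N_\delta$ target measures are pairwise $4\epsilon'$-distant. By compactness, finitely many of the neighborhoods cover the part of $J$ under consideration, each with its own $\delta$. Choose all the points $u_*$ distinct and create the traps one after the other. Each perturbation is taken so small that the earlier traps persist.

\paragraph{Step 4: sharing the volume.}
Take a fine grid, each cube of which lies in one of these neighborhoods. Divide $I'$ into $5^k$ parts, one for each color. For each cube, choose in the part of its color $N_\delta$ disjoint segments of length at least $c_k/N_\delta$, one for each trap. Here $c_k$ depends only on $k$.

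On the segment assigned to the trap at $u_*$, add $U_{j'}(u_*,\Theta^y(u,\psi_0(u)))$ to $\Theta^u$, with cut-offs in $u$ and $a$. This is arbitrarily small for large $j'$. It sends the graph of $\psi_0$ over the segment into the interior of the trap. Finally take $\omega>0$ small.

By the claim, for every parameter each of $N_\delta$ traps receives a set of volume greater than $m_1/N_\delta$. The constant $m_1=m_0c_k$ does not depend on $\delta$. This property is robust, by inner regularity of the volume.

Given fewer than $N_\delta/2$ measures, at least half of the targets are at distance at least $2\epsilon'$ from all of them. By Fatou's lemma, the upper limit defining the emergence is then at least $m_1\epsilon'/2$. Thus
\[\cE(f_a,m_1\epsilon'/3)\ge N_\delta/2 .\]
By \eqref{count}, this gives the result provided $\delta$ was chosen small enough at each $a_0$.\qed

\section{Proof that Proposition \ref{p:sinks} implies Theorem \ref{A}}\label{s:A}

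\begin{lemm}\label{closing}
Let $f$ and $K$ be as in Lemma \ref{incl}(b). For every $C$ there is $C'$ such that the following holds for all $\ell\ge1$. Suppose that $z\in W^u_{loc}(\arr x)$, that $f^\ell(z)\in W^s_{loc}(P)$, and that $W^u_{loc}(\arr x)$ and $W^s(P)$ make an angle at least $e^{-C\ell}$ at $z$. Then within $e^{-C\ell}$ of $z$ there is a periodic saddle, homoclinically related to $P$, of period at most $C'\ell$.
\end{lemm}

\begin{proof}
The first two derivatives of $f^\ell$ and of its local inverses are at most $e^{O(\ell)}$. So Lemma \ref{incl}(b), with $T$ a large multiple of $\ell$, gives a homoclinic point of $P$ as close to $z$ as required, with a comparable angle. Its transition $\Theta$ has length $O(\ell)$, and both $\|\Theta\|_{C^2}$ and $|\partial_u\Theta^u|^{-1}$ are at most $e^{O(\ell)}$.

These bounds hold on a box of size $e^{-O(\ell)}$, whose orbit passes within $e^{-C\ell}$ of $z$. If $j$ is a large multiple of $\ell$, Lemma \ref{cross} shows that $f^j\circ\Theta$ maps a strip of this box hyperbolically across it. As in the Birkhoff--Smale theorem, its fixed point is homoclinically related to $P$.
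\end{proof}

\begin{lemm}\label{rich2}
If $n=2$, $f\in\cW$ is smooth and $P$ is $\tau$-thick, then $P$ is $\alpha$-rich for every $\alpha<1+\tau$.
\end{lemm}

\begin{proof}
Let $\Sigma\subset W^s(P)$ be a small arc around $g^j(z_+)$, with $j$ large. By $(H_0)$ and $(H_4)$, every point of an arc $C^1$-close to $\Sigma$ lies on a local unstable manifold of $K$ uniformly transverse to this arc. Choose $c/\delta$ points, pairwise $\delta$-distant, on each of the $\delta^{-\tau}$ arcs given by thickness. Lemma \ref{closing} gives a suitable periodic point within $\delta/3$ of each.
\end{proof}

Let $\mathcal G_N$ be the open set of maps which have a sink of period at least $N$ and robustly satisfy $\cE(f,\epsilon)\ge\exp(\epsilon^{-n+1/N})$ for some $\epsilon<1/N$. A map in $\bigcap_N\mathcal G_N$ has infinitely many sinks and emergence of order $n$.

The families with values in $\mathcal G_N$ form an open set in each of our topologies. By Baire's theorem, it suffices to show that, for all $N$ and $R$, every smooth family in $\cW$ has a perturbation with values in $\mathcal G_N$.

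Extend the family to a neighborhood of $\I^k$. Cover $\I^k$ by finitely many cubes $J$, each of which has a neighborhood sent into one of the sets $\cN$. By openness we may treat these cubes successively. Over $J$, apply Proposition \ref{p:sinks}(i) with $\tau$ close to $1$, then Lemma \ref{rich2}, then Proposition \ref{p:sinks}(ii). This proves Theorem \ref{A}.\qed

\section{Connections at every parameter (proof of Prop.~\ref{p:conn})}\label{s:core}

\subsection{Shadowing with a central direction}

Let $\Omega\subset M^\Z$ be the closure of the set of shifts of the following orbits of $f_*$:
\begin{itemize}
\item $P$, $S$ and the orbits in $K$;
\item the orbits from $K$ to $S$ through the points of $W^u_{loc}(\arr x)\cap W^{ss}(S)$;
\item the orbits from $S$ to $K$ through the points of $B\cap W^{ss}(x)$, $x\in K$;
\item the two orbits from $S$ to $P$ through $z_\pm$;
\item one transverse orbit from $P$ to $K$, and the homoclinic orbit $(y_i)$.
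\end{itemize}
The connecting orbits form compact families which converge uniformly at both ends. Along each of them, the strong unstable line coming from the past is transverse to the center-stable hyperplane coming from the future. This is given by $(H_4)$, by $(H_1)$, or by the choice of the orbit. So $\Omega$ has a dominated splitting $E^{ss}\oplus E^c\oplus E^{uu}$ with $\dim E^c=\dim E^{uu}=1$. The center is expanded at $S$, and contracted at $P$ and on $K$.

A sequence $(z_i)$ is \emph{admissible} if it is part of a bi-infinite sequence all of whose shifts lie in a fixed small neighborhood of $\Omega$. The orbits constructed below lie in a much smaller neighborhood, so that shadowing and concatenating them preserves admissibility.

Read $f\in\cN$ in exponential charts at $z_i$ and $z_{i+1}$, and let $A_i$ be its derivative at $0$. The cocycle $(A_i)$ has a dominated splitting with uniform constants. Let $D(j,i)$ be the norm of the transport from $E^c_j$ to $E^c_i$, forward or backward. Invariant bundles depend in a Lipschitz way on the cocycle. So, for $C^2$-bounded maps, moving the sequence by $\delta$ changes $D(j,i)$ by a factor at most $Ce^{C\delta|i-j|}$.

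Consider the equation $v_{i+1}-A_iv_i=b_i$ for bounded sequences. Prescribe the $ss$-component at the initial time, the $uu$-component at the final time, and the central component at a time $t$. At an infinite end, boundedness replaces the prescribed value. We allow $t=-\infty$ for a sequence coming from $P$, and $t=+\infty$ for one tending to $S$. Solving componentwise shows that the solution operator has norm at most $C(1+G_t)$, where
\begin{equation}\label{green}
G_t=\sup_i\sum_{j\text{ between }t\text{ and }i}D(j,i).
\end{equation}
By \emph{shadowing} we mean applying the next lemma to the orbit equation with such boundary conditions, in the supremum norm.

\begin{lemm}\label{ift}
Let $G\ge4$ and $s\ge2$. Let $\Phi(p,v)$ be a $C^s$-map between Banach spaces, defined for $|p|,|v|\le G^{-1}$. Assume that $\|D^i\Phi\|\le G$ for $1\le i\le s$, that $\|D_v\Phi(0)^{-1}\|\le G$, and that $|\Phi(0)|\le G^{-6}$. For $|p|\le G^{-6}$, the map $\Phi(p,\cdot)$ has a unique zero $v(p)$ of norm at most $G^{-3}$. Moreover
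\[|v(p)-w|\le2G|\Phi(p,w)|\quad\text{for }|w|\le G^{-3},\qquad\|D^iv\|\le C_iG^{4i}\quad\text{for }1\le i\le s .\]
\end{lemm}

\begin{proof}
The map $v\mapsto v-D_v\Phi(0)^{-1}\Phi(p,v)$ is a $\frac12$-contraction of the ball. Differentiating $\Phi(p,v(p))=0$ gives $\|D^iv\|\le C_iG^{4i-2}$ by induction.
\end{proof}

The construction depends on an integer $m\to\infty$. A quantity is \emph{moderate} if it is $O(m^C)$ for some $C$, and \emph{negligible} if it is $O(m^{-C})$ for every $C$. A map is \emph{moderate} if it is defined on a ball whose inverse radius is moderate, and its derivatives up to order $R+1$ are moderate. By interpolation, a moderate map which is negligible in $C^0$ is negligible in $C^1$. All estimates will be uniform in the base parameter.

\subsection{Many neutral orbits}

Put $\rho_0=\frac1{10}d(S,K\cup\{P\})$. An \emph{$S$-run} is an orbit segment whose points, except the first $L_0$ and the last $L_0$, are within $\rho_0$ of $S$. A \emph{$K$-run} is defined likewise. The feedback used in the next lemma is in the spirit of \cite{BBD}.

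\begin{lemm}\label{neutral}
There is $L_0$ such that, for every large $L$, there is $C$ with the following property. For every parameter $a$ and every finite word in the letters $1,2,3$, there is an admissible orbit $(z_i)_{i\ge0}$ of $f_a$ such that:
\begin{itemize}
\item $z_0\in O$, and $z_N\in W^{ss}(S)$ for some $N$;
\item the segment $[0,N)$ consists of successive pairs of runs, one pair for each letter $e$: an $S$-run of length $eL^2$, then a $K$-run of length $L$ or $L^3$;
\item $D(i,j)\le C$ for all $0\le i,j\le N$.
\end{itemize}
\end{lemm}

\begin{proof}
Start from $S$ and prepend the letters one at a time. Let $z\in O$ be the current initial point. By $(H_0)$, $W^{ss}(z)$ meets some $W^u_{loc}(\arr x)$. Take the preimage of order $\ell\in\{L,L^3\}$ of the intersection point along $\arr x$. It is close to $K$, so by $(H_1)$ its strong stable manifold meets a fixed compact part of $B$. Apply $g^{eL^2}$ to this intersection. We get a point $z'\in O$ with $f_a^{eL^2+\ell}(z')\in W^{ss}(z)$.

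Uniform contraction along $W^{ss}$, along unstable manifolds in the past, and under $g$ gives the runs, with $L_0$ independent of $L$. As $L\to\infty$ and $\cN$ shrinks, every limit of shifts of these orbits lies in $\Omega$. This gives admissibility.

The central norm can be measured on $E^{cs}/E^{ss}$, which depends only on the future. Along two orbits on the same strong stable manifold it agrees up to a bounded factor, since these orbits converge exponentially. Let $\Delta(z)$ be the logarithm of the central norm from $z$ to the final time. For large $L$, the difference $\Delta(z')-\Delta(z)$ is positive if $\ell=L$, negative if $\ell=L^3$, and $O(L^3)$ in both cases. Choose $\ell=L$ exactly when $\Delta(z)\le0$. Then $\Delta$ stays bounded, and so does $D(i,j)$.
\end{proof}

Fix $L$ much larger than $L_0$, and put $b=2m\big(1+\binom{k+R}k\big)$. To a color and a sequence $\beta\in\{1,2\}^{bm^3}$ associate the word
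\[1^{2m}\ r_1\cdots r_{bm^3}\ 1^{2m},\qquad r_i=1\ 3\ [\text{color}]\ [i]\ \beta_i\ 1 .\]
The brackets are binary expansions, of fixed length $O(\log m)$, written with the digits $1$ and $2$. We call $r_i$ a \emph{record}, and the orbit given by Lemma \ref{neutral} a \emph{coded orbit}. Its length satisfies $N\le m^5$.

Split the records into $b$ consecutive \emph{groups} of $m^3$ records, delimited by times $t_0<\dots<t_b$. The \emph{site} of a record is the first point of the run of its letter $3$.

\begin{lemm}\label{sites}
There is $\rho=m^{-C}$ with the following property. Let $z,z'$ be coded orbits for parameters at distance at most $\rho$. If $z'_{i'}$ is within $4\rho$ of a site $z_i$, then $i'$ lies in a record identical to that of $i$. If moreover $z'=z$, then $i'=i$.
\end{lemm}

\begin{proof}
For large $C$, the two forward orbits stay $1/m$-close during the $O(\log m)$ steps of the record. So their runs begin and end at the same times, up to $O(L_0)$, and they read the same letters. The letter $3$ occurs only at the head of a record. Hence the records coincide, and $i'$ is within $O(L_0)$ of the time of its site.

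Suppose $z'=z$ and $j=|i-i'|\ne0$. Then advancing $j$ steps along the record moves the orbit by at most $1/m$. But $O(L^2)$ such moves lead from near $S$ to near $K$. This is impossible for large $m$.
\end{proof}

\subsection{Twin orbits as digits}

Let $\eta=m^{-C_1}$ with $C_1$ large, and let $a_*$ be a point of the grid $\eta^2\Z^k$ near $J$. Consider the $2^{bm^3}$ coded orbits of $f_{a_*}$ which carry the color of $a_*$.

Shadow each of them on $[0,N]$, with zero $ss$- and $uu$-data and with central component $x$ at time $t_0$. By \eqref{green} we can take $G=m^6$. We get orbits $z_i(a,x)$ of $f_a$, defined for $|a-a_*|,|x|\le2\eta$. For each fixed $s$ and large $m$,
\begin{equation}\label{ribbon}
\|D^sz_i\|\le C_sm^{24s}.
\end{equation}
For large $C_1$ these orbits stay within $\rho/m$ of $z_i$. The curves $x\mapsto z_i(a,x)$ are embedded arcs, nearly tangent to $E^c$, with speed bounded above and below.

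\begin{lemm}\label{twins}
Among these orbits there are $z$ and $z^1,\dots,z^b$ such that the word of $z^j$ differs from that of $z$ in the $j$-th group, and the maps
\[(a,x)\mapsto z^j_{t_l}(a,x)\quad\text{and}\quad(a,x)\mapsto z_{t_l}(a,x)\]
are at negligible distance for all $j$ and $l$. Here each orbit is evaluated at its own times $t_l$.
\end{lemm}

\begin{proof}
Embed $M$ in a Euclidean space and fix $s$. Classify the orbits by the Taylor polynomials of degree $s$, at $(a_*,0)$, of their $b+1$ maps, with coefficients rounded to precision $m^{-s}$. By \eqref{ribbon} and $\eta\le m^{-25}$, two orbits of the same class have maps at distance $O_s(m^{-s})$.

There are at most $m^{O_s(b)}$ classes, which is less than $2^{m^3}$ for large $m$. So some class has more than $2^{(b-1)m^3}$ elements. Choose $z$ in it. At most $2^{(b-1)m^3}$ words agree with that of $z$ in the $j$-th group, so the class contains a suitable $z^j$. Finally, let $s$ tend to infinity slowly enough with $m$.
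\end{proof}

We call $z$ the \emph{reference orbit} of $a_*$. Let $\epsilon=m^{-C_2}$. Let $\varphi_1,\dots,\varphi_b$ list first the dilations and then the translations
\[x\mapsto e^{\pm\epsilon2^{-i}}x,\qquad x\mapsto x\pm\epsilon2^{-i}(a-a_*)^\nu,\qquad1\le i\le m,\quad|\nu|\le R .\]
For each $j$, choose a record in the $j$-th group where $z^j$ differs from $z$. Let $z^j_{s_j}$ be its site. Precompose $f_a$ with a diffeomorphism supported in $B(z^j_{s_j},\rho)$ which sends
\[z^j_{s_j}(a,x)\quad\text{to}\quad z^j_{s_j}(a,\varphi_j(a,x))\qquad\text{for }|a-a_*|\le\eta^2,\ |x|\le\eta,\]
and which is the identity for $|a-a_*|\ge2\eta^2$. Using a tubular neighborhood of the arc, we can take it $m^C\epsilon$-close to the identity in $C^{R+2}$, with $C$ independent of $C_2$.

Do this for all $j$ and $a_*$. At a given $a$, the grid points involved have distinct colors. By Lemma \ref{sites}, the balls in use are disjoint and avoid the reference orbits of these grid points. Also, the $j$-th group of $z^j$ meets them only at the time $s_j$. Fix $C_2$ so large that the resulting family $(f'_a)$ is $\eta^2$-close to $(f_a)$ in $C^{R+2}$, and that $\epsilon\le\eta^2$.

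A \emph{control} is a map $\varphi(a,x)=e^tx+p(a)$, where $p$ is a polynomial in $a-a_*$ of degree at most $R$, and $t$ and the coefficients of $p$ are at most $\epsilon$ in modulus.

\begin{lemm}\label{block}
For every control $\varphi$, for $|a-a_*|\le\eta^2$ and $|x|\le\eta/2$, there is a moderate family of admissible pseudo-orbits of $f'_a$, with negligible jumps, going from $z_{t_0}(a,x)$ to $z_{t_b}(a,\varphi(a,x))$.
\end{lemm}

\begin{proof}
By binary expansion, $\varphi$ is, up to $O(2^{-m})$, the ordered composition of some of the $\varphi_j$. In the $j$-th group follow $z^j$ if $\varphi_j$ is used, and $z$ otherwise. The coordinate $x$ changes by $\varphi_j$ in the first case and does not change in the second. The jumps between groups are negligible by Lemma \ref{twins}.
\end{proof}

An orbit $w$ of $f'_a$ \emph{follows the reference} if, after a shift of time, it is within $\eta^{3/2}$ of $z_i$ for $m\le i\le N$. Its \emph{coordinate} $x(w)$ is then its central component at time $t_0$.

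\begin{lemm}\label{match}
If $|a-a_*|\le\eta^2$ and $w$ follows the reference, then $d\big(w_i,z_i(a,x(w))\big)$ is negligible for $t_0\le i\le t_b$.
\end{lemm}

\begin{proof}
Both are orbits of $f_a$. Their difference solves a linear equation whose coefficients are $m^{C}\eta$-close to $A_i$, with $C$ independent of $C_1$. This equation has a dominated splitting with bounded central norms. The $ss$- and $uu$-components of the difference are $O(e^{-cm})$ on $[t_0,t_b]$, since $t_0-m$ and $N-t_b$ are at least $m$. By the choice of $x(w)$, the central component is $O(e^{-cm})$ at time $t_0$, and hence at all times.
\end{proof}

\subsection{Reduction to the line}

Fix a parameter $a_0$ near $J$, and let $a_*$ be the nearest grid point.

\begin{lemm}\label{loops}
There are $x_0$, with $|x_0|\le\eta/4$, and the following moderate families of admissible orbits of $f'_a$, centered at $a=a_0$.
\begin{itemize}
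\item An \emph{entry} comes from $P$ and follows the reference with coordinate $x_{in}(a)$.
\item An \emph{exit} follows the reference with coordinate $x_{out}(a)$ and converges to $S$.
\item Three \emph{loops}, indexed by $e\in\{+,-,0\}$, follow the reference twice: first with a variable coordinate $x$, centered at some $x_e$, and then with coordinate $\Gamma_e(a,x)$.
\end{itemize}
The numbers $x_{in}(a_0)$, $x_{out}(a_0)$, $x_e$ and $\Gamma_e(a_0,x_e)$ are within $\epsilon^2$ of $x_0$. The derivatives $\Gamma'_e=\partial_x\Gamma_e(a_0,x_e)$ have moderate inverses, and
\[\Gamma_+'>1,\qquad0<\Gamma'_-<1,\qquad\Gamma'_0<0 .\]
\end{lemm}

\begin{proof}
The reference $(z_i)_{i\ge0}$ is an $O(\eta^2)$-pseudo-orbit of $f'_{a_0}$. Shadow it with $t=+\infty$ and $G=m^6$. By $(H_0)$, we can slide the initial point of the resulting orbit along $W^{ss}$ onto some $W^u_{loc}(\arr x)$. We obtain an orbit $\zeta$ which comes from $K$, follows the reference and converges to $S$. Put $x_0=x(\zeta)$. Shadowing $(\zeta_i)_{i\ge0}$ for nearby $a$ gives the exit.

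Let $T_1,T_2$ be large multiples of $\lceil\log m\rceil$. Lemma \ref{incl}(b) gives an orbit segment $\xi$, of length comparable to $T_2$, from within $e^{-T_2}$ of $P$ to within $e^{-T_2}$ of $\zeta_0$. The center is uniformly contracted along $\xi$. Concatenate
\[(\zeta_i)_{0\le i\le N+T_1},\qquad\text{the orbit of }z_\pm\text{ from time }-T_1\text{ to }T_2,\qquad\xi,\qquad(\zeta_i)_{0\le i\le N}.\]
The jumps are at most $Ce^{-c\min(T_1,T_2)}$, which we take to be smaller than $\epsilon^3$.

Shadow this sequence, placing the central condition at the time of $z_\pm$. Starting from that time, the center is contracted in both directions until it reaches the neutral segments. So \eqref{green} allows $G=m^6$, whatever the multiples $T_1,T_2$. We obtain a true orbit whose two coordinates are within $\epsilon^2$ of $x_0$.

Now shadow this true orbit again, with variable $a$ and with the central condition at the first time $t_0$. This time $G$ is a higher power of $m$, since $D(i,j)\le Ce^{C(T_1+T_2)}$. We get a moderate loop. The logarithm of $|\Gamma'|$ is a positive term comparable to $T_1$, minus a term comparable to $T_2$, plus $O(1)$. So we can make $|\Gamma'|$ larger or smaller than $1$.

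Orient $\gamma$. The forward iterates of its tangent vectors at $z_+$ and $z_-$ induce the same orientation of $E^c(P)$. These two vectors lie on opposite sides of $\cF^{uu}$, so their backward iterates induce opposite orientations of $E^c(S)$. Exchanging $z_+$ and $z_-$ therefore changes the sign of $\Gamma'$. This gives the three loops.

For the entry, concatenate the homoclinic orbit $(y_i)_{i\le T}$, one of the segments $\xi$, and $(\zeta_i)_{0\le i\le N}$. Here $T$ is any sufficiently large integer which is $O(\log m)$. Shadow with $t=-\infty$ and $G=m^6$.
\end{proof}

\subsection{Steering a jet}

Take $a_0$ and $x_0$ as origins. Absorb the translations of size $\epsilon^2$ into the controls. We may then assume that $x_{in}(0)=x_{out}(0)=0$ and $\Gamma_e(0,0)=0$. At each passage along the reference, all controls of size at most $\epsilon_1=c\epsilon$ remain available.

A \emph{chain} is an alternating composition of such controls and of maps $\Gamma_e$, of moderate length, with two properties. Every factor fixes $0$ at $a=0$. The derivatives at this point of all subcompositions are uniformly moderate, as are their inverses. By Lemma \ref{ift}, applied to the recursion on $x$, a chain, its subcompositions and their inverses are moderate maps.

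Negative multipliers were used in \cite{BCP} to slow down the unfolding of a cycle. The correction below, made one order at a time, resembles stabilization by bounded controls \cite{Te92}.

\begin{lemm}\label{steer}
There is a chain $\Psi$ such that the $R$-jet of $\Psi(a,x_{in}(a))-x_{out}(a)$ vanishes at $a=0$.
\end{lemm}

\begin{proof}
Begin with $\Gamma_0$ and append $\lceil m/\epsilon\rceil$ loops. Use $\Gamma_+$ when the current derivative has modulus at most $1$, and $\Gamma_-$ otherwise. The derivative remains negative, and the logarithm of its modulus remains $O(\log m)$. Insert the same dilation $e^t$ before each loop. For some $|t|\le\epsilon_1/2$ we get a chain $H$ with
\[H(0,0)=0,\qquad\partial_xH(0,0)=-1 .\]
By Lemma \ref{ift}, $H(a,\cdot)$ has a moderate fixed point $x_H(a)$.

Suppose that a moderate function satisfies $x(a)=x_H(a)+h(a)+O(|a|^{j+1})$, where $h$ is homogeneous of degree $j$ and $1\le j\le R$. If $p$ is homogeneous of degree $j$, then
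\[H\big(a,x(a)+p(a)\big)=x_H(a)-h(a)-p(a)+O(|a|^{j+1}).\]
Choose a moderate integer $\ell$ such that the coefficients of $h/\ell$ are at most $\epsilon_1/2$. Apply $H$ exactly $\ell$ times, with the translations $p=-h/\ell,\ h/\ell,\ -h/\ell,\dots$ merged into its first control. This removes the term of degree $j$.

Since $\partial_xH(0,0)=-1$, the composition is again a chain. So the new function is moderate, and we can pass to degree $j+1$. After $R$ stages, $x_{in}$ is sent to a function with the same $R$-jet as $x_H$.

The same argument with $H^{-1}$, starting from $x_{out}$, gives a chain which sends the $R$-jet of $x_H$ to that of $x_{out}$. Compose the two chains.
\end{proof}

\subsection{End of the proof of Proposition \ref{p:conn}}

There is $T_*=O(\log m)$ such that the loops, the exit, the pseudo-orbits of Lemma \ref{block}, and the entry after time $T$ all visit $B(S,2\rho_0)$ at least once in any $T_*$ consecutive steps. We may assume that every $T\ge T_*$ of size $O(\log m)$ is allowed for the entry.

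Let $\eta'=m^{-C_3}$. \emph{All the exponents $C$ below are independent of $C_3$.} For each point $a_0$ of the grid $\eta'\Z^k$ near $J$ we build $q$ connections. Give each of them a label $\iota\in\{1,\dots,5^kq\}$ which encodes the color of $a_0$ and its number among the $q$ copies. Use for it the entry with $T=3\iota T_*$.

\paragraph{An orbit with one small jump.}
Concatenate the entry, the pseudo-orbits of Lemma \ref{block} and the loops prescribed by $\Psi$, and the exit. The junctions are made at the times $t_0$ and $t_b$ of the passages along the reference. We get a bi-infinite sequence $Z(a)$, moderate in $a$, indexed so that $Z_0$ is near $y_0$. By Lemmas \ref{block}, \ref{match} and \ref{steer}, its jumps are negligible at $a_0$. They are at most $m^C\eta'^{R+1}$ for $|a-a_0|\le2\eta'$.

Differentiate the part between the entry and the exit with respect to its initial coordinate $x$, at $a=a_0$. We get nearly central vectors whose norms and inverse norms are moderate. The derivative cocycle sends each to the next up to a negligible error. As the length is moderate, the central norms of $Z(a_0)$ on this part are moderate. The same holds on the entry and the exit, apart from their tails at $P$ and $S$.

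Now solve the orbit equation on $\Z$ with one extra unknown $\kappa\in\R$, the size of a central displacement at time $0$. In the linearized equation, the central component is solved forward from $-\infty$ and backward from $+\infty$, and $\kappa$ absorbs the discrepancy. So the inverse is moderate.

Lemma \ref{ift} gives a moderate sequence $\tilde Z(a)$ which is an orbit of $f'_a$ except for a displacement $\kappa(a)$ at time $0$. Since $Z(a)$ is an approximate solution, $|\kappa|\le m^C\eta'^{R+1}$ for $|a-a_0|\le2\eta'$. Also $\|D^{R+1}\kappa\|\le m^C$. Interpolation gives
\begin{equation}\label{kick}
\|D^j\kappa\|\le m^C\eta'^{\,R+1-j},\qquad0\le j\le R .
\end{equation}

\paragraph{Room for the correction.}
We claim that there is $\rho'=m^{-C}$ such that $\tilde Z_0(a)$ is $4\rho'$-distant from every other point of its sequence, and from all points of the other sequences defined at $a$.

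A closer point has a forward orbit which stays $\rho_0$-close to that of $\tilde Z_0(a)$ during $(3\cdot5^kq+1)T_*$ steps. This orbit avoids $B(S,2\rho_0)$ for more than $T_*$ consecutive steps. So the point lies in the initial part of its sequence, the part which shadows $(y_i)$. Since $y_0$ is isolated in the closure of $(y_i)$, it is the point of index $0$.

But distinct sequences defined at $a$ have distinct labels $\iota<\iota'$. The first visits $B(S,2\rho_0)$ between the times $3\iota T_*$ and $(3\iota+1)T_*$, while the second is near $P$. This proves the claim.

\paragraph{The correction.}
Precompose $f'_a$ with a diffeomorphism supported in $B(\tilde Z_0(a),\rho')$ which realizes the displacement $\kappa(a)$ for $|a-a_0|\le\eta'$ and is the identity for $|a-a_0|\ge2\eta'$. These perturbations have disjoint supports. By \eqref{kick}, their $C^R$-size is at most $m^C\eta'$. Choose $C_3>C$ and let $m\to\infty$.

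Over the cube $|a-a_0|<\eta'$, the sequence $\tilde Z(a)$ is now a true orbit. Its tails stay near $P$ and $S$, so they lie in $W^u_{loc}(P)$ and $W^{ss}(S)$. It is admissible, so the tangent line $E^{uu}$ of $W^u(P)$ is transverse to $E^{cs}$. Hence it is a connection. By the claim, the collection is separated.\qed

\section{Proof of Theorem \ref{B}}\label{s:B}

The map $F$ contracts $n-2$ directions very strongly. To reach order $n$ we enlarge the homoclinic class of $P$ outside $V$. In a chart of $M$, place three pieces far apart.
\begin{enumerate}[(1)]
\item On $V$, let $f=F$.
\item On a translate $V'$ of $V$, let $f^{-1}$ be the translate of $F$, and let $P'$ be the translate of $P$. For $f$, the stable manifold of $P'$ is a curve. On $f^{-1}(V')$, the derivative of $f$ strictly preserves a thin cone field $\mathcal C$ around $\partial_{h_1}$.
\item Take disjoint segments $I_\omega\subset(-\frac14,\frac14)$ and distinct integers $j_\omega$, for $\omega\in\{\pm1\}^{n-2}$. Let $Q$ map each $I_\omega$ onto $[-1,1]$ by an increasing affine map. On $I_\omega\times[-2,2]^{n-2}\times[-1,1]$, let
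\[f(u,c,s)=\big(Q(u),\tfrac13(2c+\omega),\varepsilon^2s+j_\omega\varepsilon\big).\]
\end{enumerate}
The maximal invariant set $K'$ of the third piece is a horseshoe whose local unstable manifolds are $u$-lines. Apply the argument of Example \ref{ex} to each coordinate of $c$. It shows that, robustly, every curve $C^1$-close to $\Gamma_*=\{(\frac12,0)\}\times[-1,1]$ meets one of these manifolds.

Add three more branches.
\begin{enumerate}[(a)]
\item The first sends a small ball at a point of $W^u_{loc}(P)$ to a small ball at a point of $W^s_{loc}(K')$, making these manifolds transverse.
\item The second sends a thin tube around $\Gamma_*$ into a small ball at a point of $W^s_{loc}(P')$. It maps $\Gamma_*$ into $W^s_{loc}(P')$, and $\partial_u$ to the direction $\partial_{h_1}$.
\item The third sends a small ball at a point $x_*\in W^u_{loc}(P')$ to a small ball at a point of $W^s_{loc}(P)$. It maps $\partial_{h_1}$ to the direction $\partial_u$.
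\end{enumerate}
On the invariant curves, choose these points at $u=\frac12$. On the invariant hypersurfaces, choose them at $h_1=\frac12$ or $s=\frac12$. Then the domains of all the branches are disjoint balls, and so are their images. We can take all the branches orientation preserving. By the disc theorem \cite{Pal}, they extend to a diffeomorphism of $M$. Let $\cW$ be a small $C^1$-neighborhood of it.

\begin{lemm}\label{richn}
Let $f\in\cW$ be smooth. If $P$ is $\tau$-thick for $f$ and $P'$ is $\tau$-thick for $f^{-1}$, then $P$ is $\alpha$-rich for every $\alpha<n-2+2\tau$.
\end{lemm}

\begin{proof}
By (c), there are transverse $(n-1)$-discs $\Sigma\subset W^s(P)$ and $\Sigma'\subset W^u(P')$ near $x_*$, and $\Sigma$ is transverse to $\mathcal C$. Thickness gives $\delta^{-\tau}$ discs near each of them. Their pairwise intersections contain $(n-2)$-discs of uniform size. On these, choose $c\delta^{-(n-2+2\tau)}$ points which are pairwise $\delta$-distant.

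Let $x$ be one of these points. In its stable disc, take an arc of length $\delta/10$ through $x$, uniformly transverse to its unstable disc. The backward orbit of $x$ is uniformly hyperbolic and reaches $W^u_{loc}(P')$ in $O(|\log\delta|)$ steps. By the inclination lemma and (b), a preimage of the arc, of order $\ell=O(|\log\delta|)$, contains a curve $C^1$-close to $\Gamma_*$.

This curve lies in $W^s(P)$, and it meets a local unstable manifold of $K'$ at a point $z$. The tangent line of that manifold enters $\mathcal C$ by (b) and stays in $\mathcal C$ up to time $\ell$. At that time it is uniformly transverse to $W^s(P)$. So the angle at $z$ is at least $e^{-O(\ell)}$.

By (a), Lemma \ref{closing} applies to $K'$. With a large constant $C$, it gives a periodic saddle of period $O(|\log\delta|)$, homoclinically related to $P$, whose orbit passes within $\delta/5$ of $x$.
\end{proof}

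For $f\in\cW$, both $f$ on $V$ and $f^{-1}$ on $V'$ belong to the setting of Section \ref{s:setting}. Argue as in Section \ref{s:A}. Over each small cube $J$, apply Proposition \ref{p:sinks}(i) to $(f_a)$ and then to $(f_a^{-1})$, with $\tau$ close to $1$. Lemma \ref{richn} and Proposition \ref{p:sinks}(ii) then give a perturbation with values in $\mathcal G_N$ over $J$. Baire's theorem concludes the proof.\qed

\end{document}
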